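# Logarithmic Sobolev inequalities and spectral gaps on loop spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed Riemannian manifold with positive Ricci curvature. We prove the logarithmic Sobolev inequality, with no potential term, on every component of the based and free loop spaces of $M$, for the $H^1$ metric and the Brownian loop measure. In particular, the Laplacian on the loop space of a round sphere has a spectral gap. Nonnegative curvature does not suffice for the logarithmic Sobolev inequality. We also settle Gross's problem for the invariant $H^1$ metric on a loop group: there is a spectral gap, but the potential in his logarithmic Sobolev inequality cannot be removed, and we find its optimal coefficient.

## 1. Introduction

Let $M$ be a closed connected Riemannian $n$-manifold, and let $p_t$ be the heat kernel of $\frac12\Delta$. We consider two spaces of continuous paths.

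* The space $\Omega_{x,y}$ of paths $[0,1]\to M$ from $x$ to $y$. It carries the Brownian bridge measure $\mu_{x,y}$ and the metric $\int_0^1|\nabla_{\dot\gamma}X|^2dt$ on fields with $X_0=X_1=0$.
* The free loop space $LM$. It carries the rotation invariant probability measure proportional to $\int_M p_1(x,x)\mu_{x,x}\,dx$ and the metric $\int_0^1(|X|^2+|\nabla_{\dot\gamma}X|^2)\,dt$.

The second metric is the $s=1$ metric whose connection and curvature are studied by Maeda, Rosenberg and Torres-Ardila [MRT]. Along Brownian paths, $\nabla_{\dot\gamma}$ is defined by stochastic parallel transport.

For a smooth cylinder function $F=f(\gamma_{t_1},\dots,\gamma_{t_k})$, let $DF$ be the gradient and put
$$\mathcal E(F)=\mu(|DF|^2),\qquad \operatorname{Ent}_\mu(F^2)=\mu\Big(F^2\log\frac{F^2}{\mu(F^2)}\Big).$$
The form $\mathcal E$ is closable ([DR, D94]; for $LM$ see §5). We write $\mathcal D$ for the domain of its closure. The associated operator $d^*d$ is the Laplacian, or Ornstein–Uhlenbeck operator, of the loop space.

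The first global question about this geometry is whether $d^*d$ has a spectral gap. This is the degree zero case of an $L^2$ Hodge decomposition. A stronger question, going back to Gross [G91], is whether the logarithmic Sobolev inequality (LSI) $\operatorname{Ent}_\mu(F^2)\le C\mathcal E(F)$ holds.

### Previous results

For paths with a free endpoint, both answers are positive (Fang [Fa], Aida–Elworthy [AE], Hsu [H97]). For loops the following was known.

* An LSI with an added unbounded potential holds on loop groups (Gross [G91]) and over compact manifolds (Aida [A96], Gong–Ma [GM]). Driver's survey [D04] lists the necessity of Gross's potential as an open question.
* Inequalities without a potential hold for other measures (Driver–Lohrenz [DL], Gong–Röckner–Wu [GRW]).
* The form is irreducible over simply connected manifolds (Gross [G93], Aida [A98]), and local Poincaré inequalities hold (Eberle [E03]).
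* There are metrics on spheres for which the loop space has no spectral gap (Eberle [E02]).
* There is a gap over hyperbolic space (Chen–Li–Wu [CLW10]) and over certain other manifolds with a pole (Aida [A15]).
* For simply connected $M$ with $\mathrm{Ric}>0$, Chen, Li and Wu [CLW11] proved the weak Poincaré inequality $\operatorname{Var}F\le s^{-\alpha}\mathcal E(F)+s\|F\|_\infty^2$ on based loops, for each $\alpha>0$ and all small $s$.

Aida [A15] records that no compact simply connected manifold was known whose loop space has a spectral gap. I know of no later example.

### New results

Our hypothesis is that the Ricci curvature is positive on average along geodesics.

**(P)** There are $\Lambda,\kappa>0$ such that $\int_0^\Lambda\mathrm{Ric}(\dot\sigma,\dot\sigma)\,ds\ge\kappa\Lambda$ for every unit speed geodesic $\sigma$.

This holds if $\mathrm{Ric}>0$. More generally, it holds if $\mathrm{Ric}+\nabla^2f>0$ for some smooth $f$.

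**Theorem 1.** *Assume (P), and let $(\Omega,\mu)$ be $\Omega_{x,y}$ or $LM$. There is a constant $C$, depending only on $M$, such that*
$$\operatorname{Ent}_\mu(F^2)\le C\mathcal E(F)+C\mu(F^2),\qquad F\in\mathcal D.\tag{1.1}$$
*The space $\Omega$ has finitely many components, and the LSI holds for the normalized restriction of $\mu$ to each. In particular, if $M$ is simply connected, there is $C'=C'(\Omega)$ with*
$$\operatorname{Ent}_\mu(F^2)\le 2C'\mathcal E(F),\qquad \operatorname{Var}_\mu(F)\le C'\mathcal E(F),\qquad F\in\mathcal D .$$

Condition (P) is invariant under scaling of the metric, so the theorem covers bridges of every duration. It applies to all simply connected compact symmetric spaces of positive dimension. Strict positivity is needed.

**Proposition 2.** *For every $n\ge2$ there is a metric of nonnegative sectional curvature on $S^n$ for which (1.1) fails on the free loop space and on some $\Omega_{x,x}$.*

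Loop groups carry a second $H^1$ metric, the invariant one. It is not induced by a metric on the group (see [MRT, §3]), and it is the metric Gross used. Let $G$ be a nontrivial compact, connected, simply connected Lie group with a bi-invariant metric, and let $\mu=\mu_{e,e}$. Let $\mathbb H=H^1_0([0,1],\mathfrak g)$, with squared norm $\int|\dot h|^2$. Define $\mathcal E^G$ as above, using the derivatives
$$\partial_hF(\gamma)=\tfrac{d}{d\epsilon}\big|_{\epsilon=0}F(e^{\epsilon h}\gamma),\qquad h\in\mathbb H.$$
Put $R=\int_0^1\circ\,d\gamma\,\gamma^{-1}\in\mathfrak g$.

**Theorem 3.** *(a) The form $\mathcal E^G$ has a spectral gap: $\operatorname{Var}_\mu(F)\le C\mathcal E^G(F)$.*

*(b) The inequality*
$$\operatorname{Ent}_\mu(F^2)\le C\mathcal E^G(F)+\mu\big((\theta|R|^2+C)F^2\big)\tag{1.2}$$
*holds for all $F$, with some finite $C$, if and only if $\theta\ge\frac12$. In particular, the LSI is false for $\mathcal E^G$.*

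Thus, on the same probability space, the LSI holds for the Levi-Civita $H^1$ metric and fails for the invariant one.

### Method

Under a perturbed measure $\nu=\rho\mu$, the path is a Brownian motion with drift. Up to an error controlled by the Fisher information of $\nu$, positive Ricci curvature makes the size of the drift grow exponentially in time. The same is true for the time-reversed path. But a large drift is essentially the velocity of the path, so the forward and backward drifts have almost the same size. They cannot both grow, in opposite directions of time, unless both are small. This argument is in §4. In §3 we show that the resulting bound controls the entropy, despite the singularity at the pinned endpoint.

The representation of entropy by a drift is due to Föllmer [Fö], and Lehec [L] used it to prove functional inequalities. The growth of the drift is a form of the Bakry–Émery computation. Forward and backward drifts are combined in the theory of Schrödinger bridges; see Conforti [C].

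## 2. Standard facts

Let $P$ be Wiener measure on paths from $x$, with its natural filtration $\mathcal F_t$. Let $u_t:\mathbb R^n\to T_{\gamma_t}M$ be the horizontal lift of a fixed frame, and let $\beta=\int u^{-1}\circ d\gamma$. Then $\beta$ is a $P$-Brownian motion. Put $A_t=\frac12u_t^{-1}\mathrm{Ric}\,u_t$, and let $\mathsf R_t$ be the curvature tensor read in the frame $u_t$. For $T<1$, the density of $\mu_{x,y}$ on $\mathcal F_T$ is $p_{1-T}(\gamma_T,y)/p_1(x,y)$.

**(F1) Heat kernel bounds** [H02, Ch. 5]. For $\tau\le1$ and $d=d(z,y)$,
$$C^{-1}e^{-Cd^2/\tau}\le\tau^{n/2}p_\tau(z,y)\le Ce^{-d^2/C\tau},\qquad|\nabla_z\log p_\tau(z,y)|\le C(\tau^{-1/2}+d/\tau).$$

**(F2) Integration by parts** [B, D92, FM]. Let $h$ be adapted, with $h_0=0$ and $P[\int_0^T|\dot h|^2]<\infty$. Let $\partial_h$ be the derivative along the field $u_th_t$. For cylinder functions $\Phi$ on $[0,T]$,
$$P[\partial_h\Phi]=P\Big[\Phi\int_0^T\langle\dot h+Ah,d\beta\rangle\Big].$$
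For deterministic $h$, the formula also holds with $\Phi\beta_T^j$ in place of $\Phi$, where
$$\partial_h\beta_T=h_T+\int_0^TAh\,dt-\int_0^Tq\,d\beta,\qquad q_t=\int_0^t\mathsf R_s(\circ\, d\beta_s,h_s).\tag{2.1}$$
Both statements come from differentiating at $\epsilon=0$ the Girsanov identity for $\int e^{-\epsilon q}d\beta+\epsilon\int(\dot h+Ah)\,dt$.

**(F3) Time reversal.** The map $\gamma\mapsto\gamma_{1-\cdot}$ sends $\mu_{x,y}$ to $\mu_{y,x}$. It preserves $|DF|$ and the lengths $|\beta_t-\beta_s|$ of corresponding increments, for $0<s<t<1$. Indeed, parallel transport and anti-development are limits in probability of those of geodesic polygons.

**(F4) Removing defects** (Wang [W, Cor. 1.2 and 1.3], extending Miclo [Mi]). Consider a conservative symmetric Dirichlet form on a probability space, for which only constants have zero energy. Then (1.1) implies the LSI. Likewise, $\mu(F^2)\le C\mathcal E(F)+C\mu(|F|)^2$ implies a spectral gap.

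**(F5) Lipschitz functions.** A bounded function $F$ that is Lipschitz for the uniform distance lies in $\mathcal D$, with $|DF|\le C\operatorname{Lip}F$. The gradient of a function in $\mathcal D$ vanishes almost everywhere on each level set.

## 3. Entropy is controlled by the anti-development

This section needs no curvature assumption. Fix a smooth, strictly positive cylinder function $\rho$ on $\Omega_{x,y}$, with times $0<t_1<\dots<t_k<1$ and $\mu_{x,y}(\rho)=1$. Write $E$ for expectation under $\nu=\rho\mu_{x,y}$ and $\|\cdot\|$ for the $L^2(\nu)$ norm. Put
$$H=E\log\rho,\qquad I=E|D\log\rho|^2,\qquad S=\sup_{0<s<t<1}\|\beta_t-\beta_s\|.$$
Constants $C$ depend only on $M$. The parameter $T\in(t_k,1)$ is always taken close to $1$; how close may depend on $\rho$.

On $\mathcal F_T$ we have $\nu=\Phi P$, where $\Phi=\rho\,p_{1-T}(\gamma_T,y)/p_1(x,y)$. By Girsanov's theorem,
$$d\beta_t=dW_t+b_t\,dt,\qquad 0\le t<1,$$
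where $W$ is a $\nu$-Brownian motion. The drift $b$ is adapted, right-continuous, and bounded on each $[0,T]$. For $t>t_k$ it equals $u_t^{-1}\nabla\log p_{1-t}(\gamma_t,y)$. Applying (F2) to $\Phi$ gives
$$E\int_0^T\langle\dot h+Ah,b\rangle\,dt=E\,\partial_h\log\rho+E\langle h_T,b_T\rangle.\tag{3.1}$$

The law of $\gamma_T$ under $\nu$ has density $r_T(z)p_{1-T}(z,y)$, where $r_T(z)$ is jointly continuous up to $T=1$ and $r_1(y)=1$. By (F1), $E\,d(\gamma_T,y)^2\le C(1-T)$ for $T$ close to $1$. Hence
$$(1-T)\|b_T\|^2\le C,\qquad E\log p_{1-T}(\gamma_T,y)\ge-\tfrac n2\log(1-T)-C.\tag{3.2}$$
In particular $\int_0^1\|b_t\|\,dt<\infty$, so $S<\infty$. Note also that $\|\beta_t\|\le S$.

We compare $\beta$ with the Euclidean bridge $B$ driven by $W$:
$$c_t=\int_0^t\frac{dW_s}{1-s},\qquad B_t=(1-t)c_t=W_t-\int_0^tc_s\,ds .$$
Here $\|c_t\|^2=nt/(1-t)$. Put $K_T=E\int_0^T|b+c|^2dt$. For every interval $U\subset[0,T]$,
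$$\int_U\|b_t\|\,dt\le\sqrt{|U|}\,\big(\sqrt{K_T}+2\sqrt n\big).\tag{3.3}$$

**Proposition 4.** $\;H+\frac14\sup_{T<1}K_T\le C(1+I+S^2)$.

*Proof.* By Girsanov's theorem, $E\log\Phi=\frac12E\int_0^T|b|^2$. Also $E\int_0^T|c|^2=-n\log(1-T)-nT$. By (3.2), the logarithmic divergences cancel:
$$H\le\tfrac12E\int_0^T(|b|^2-|c|^2)\,dt+C.$$
Let $h=\beta-B$. This process is adapted and $\dot h=b+c$. Since $\frac12(|b|^2-|c|^2)=\langle\dot h,b\rangle-\frac12|\dot h|^2$, formula (3.1) gives
$$H+\tfrac12K_T\le E\,\partial_h\log\rho+E\langle\beta_T,b_T\rangle-E\int_0^T\langle Ah,b\rangle\,dt+C.\tag{3.4}$$
We have used $\|B_T\|\,\|b_T\|\le C$, which follows from (3.2).

The term $E\langle\beta_T,b_T\rangle$ requires a second integration by parts. Let $(e_j)$ be the standard basis and put $k^j_t=(t/T)e_j$. Apply (F2) to $\Phi\beta_T^j$ in the direction $k^j$, and sum over $j$. With $k_t=(t/T)\beta_T$ and $\Theta=\sum_j\partial_{k^j}\beta_T^j$, we get
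$$E\langle\beta_T,b_T\rangle+E\,\partial_k\log\rho+E\Theta=\frac{\|\beta_T\|^2}T+E\Big\langle\beta_T,\int_0^T\frac tTA\,d\beta\Big\rangle .$$

Let $\bar h_t=h_t-(t/T)h_T$ on $[0,T]$, extended by zero to $[0,1]$. Then $h-k=\bar h-(t/T)B_T$ on $[0,T]$. The derivative of $\log\rho$ in the direction $(t/T)B_T$ tends to $0$ in $L^1(\nu)$ as $T\to1$. So (3.4) becomes
$$H+\tfrac12K_T\le\sqrt I\Big(E\int_0^T|\dot{\bar h}|^2\Big)^{1/2}+\frac{\|\beta_T\|^2}T+\mathrm{Err}+C,\tag{3.5}$$
where
$$\mathrm{Err}=E\Big\langle\beta_T,\int_0^T\frac tTA\,d\beta\Big\rangle-E\int_0^T\langle Ah,b\rangle\,dt-E\Theta.$$
Moreover,
$$E\int_0^T|\dot{\bar h}|^2=K_T-\|h_T\|^2/T.\tag{3.6}$$

We claim that $|\mathrm{Err}|\le C(1+S)(1+\sqrt{K_T})$. Let $Z=\int\sigma\,d\beta+\int\alpha\,dt$ have adapted coefficients bounded by $C$. By (3.3),
$$\|Z_T\|\le C(1+\sqrt{K_T}),\qquad\Big|E\int_0^T\langle\beta,dZ\rangle\Big|\le CS(1+\sqrt{K_T}).\tag{3.7}$$
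This bounds the first term of $\mathrm{Err}$. The second is bounded using (3.3) and $\|h_t\|\le S+\sqrt n$. For the third, take the trace in (2.1):
$$\Theta=n+\int_0^T\frac tT\operatorname{tr}A\,dt+2\int_0^T\langle Z,d\beta\rangle,\qquad Z_t=\int_0^t\frac sTA_s\circ d\beta_s .$$
This $Z$ has bounded Itô coefficients. By the product rule,
$$\int_0^T\langle Z,d\beta\rangle=\langle Z_T,\beta_T\rangle-\int_0^T\langle\beta,dZ\rangle+O(1),$$
so (3.7) proves the claim.

We have shown that
$$H+\tfrac12K_T\le\sqrt{IK_T}+2S^2+C(1+S)(1+\sqrt{K_T}).$$
Young's inequality finishes the proof. ∎

## 4. Positive Ricci curvature controls the anti-development

Keep the notation of §3 and put $J=\sqrt{1+I}$. Write $\log\rho=g(\gamma_{t_1},\dots,\gamma_{t_k})$, and define
$$\xi_t=\sum_i(1_{t<t_i}-t_i)\,u_{t_i}^{-1}\nabla_ig.$$
Then $\partial_h\log\rho=\int_0^1\langle\xi,\dot h\rangle$ whenever $h_0=h_1=0$, and $I=\int_0^1\|\xi_t\|^2dt$. Let $\zeta_t$ be the right-continuous version of $E[\xi_t\mid\mathcal F_t]$, so that $\int_0^1\|\zeta_t\|^2dt\le I$. Set
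$$m_t=b_t-\zeta_t,\qquad\phi(t)=\|m_t\|.$$

**Lemma 5.** *The process $\mathcal N_t=m_t-\int_0^tAb\,ds$ is a continuous $\nu$-martingale on $[0,1)$.*

*Proof.* Let $s<t<T$, and let $v$ be a bounded $\mathcal F_s$-measurable vector. Apply (3.1) to $h=\chi_\delta v$. Here $\chi_\delta$ is the trapezoid that rises from $0$ to $1$ on $[s,s+\delta]$ and returns to $0$ on $[t,t+\delta]$. Letting $\delta\to0$ gives
$$E\Big\langle v,\;(b_s-\xi_s)-(b_t-\xi_t)+\int_s^tAb\,dr\Big\rangle=0.$$
This is the martingale property. The martingale is continuous because $\nu$ is equivalent to $P$ on the Brownian $\sigma$-field $\mathcal F_T$. ∎

**Lemma 6.** *Assume (P). There is $a>0$, depending only on $M$, such that*
$$\phi(t)\ge e^{a(t-s)}\phi(s)-CJ,\qquad0\le s\le t<1.$$

*Proof.* We first construct a corrector $\psi$ on $TM$. If $\mathrm{Ric}>0$, one can take $\psi=0$.

Let $\varphi_s$ be the geodesic flow, $\mathcal X$ its generator, and $\mathrm r(v)=\mathrm{Ric}(v,v)$. For unit vectors $v$ put
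$$\psi_0(v)=\int_0^\Lambda(1-s/\Lambda)\,\mathrm r(\varphi_sv)\,ds.$$
Then $\mathrm r+\mathcal X\psi_0=\Lambda^{-1}\int_0^\Lambda\mathrm r\circ\varphi_s\,ds\ge\kappa$. Extend $\psi_0$ to be positively homogeneous of degree one. Let $\psi(v)=\chi(|v|/r_0)\psi_0(v)$, where $\chi$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Fix $r_0$ so large that the vertical Hessian of $\psi$, which is $O(1/r_0)$, has norm at most $1$. Then
$$(\mathrm r+\mathcal X\psi)(v)\ge\kappa|v|^2-C.$$
The function $\psi$ and its first two horizontal derivatives are $O(|v|)$. Its vertical gradient and its mixed second derivatives are bounded.

Let $\Psi_t=|m_t|^2+\psi(u_tm_t)+C_0$, with $C_0$ chosen so that $\Psi\ge1$. We apply Itô's formula. The frame $u$ moves horizontally, driven by $dW+b\,dt$, and $dm=Ab\,dt+d\mathcal N$. The finite variation part of $d\Psi$ has four contributions.

1. Since $b=m+\zeta$, the first-order drift is
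$$2\langle m,Ab\rangle+\langle\nabla^{\rm hor}\psi,b\rangle+\langle\nabla^{\rm ver}\psi,Ab\rangle=(\mathrm r+\mathcal X\psi)(um)+O\big((1+|m|)(1+|\zeta|)\big).$$
2. The horizontal second derivatives contribute $O(|m|)\,dt$.
3. The vertical second derivatives, including those of $|m|^2$, contribute at least $\frac12d[\mathcal N]$, where $[\mathcal N]=\sum_j[\mathcal N^j,\mathcal N^j]$.
4. The mixed derivatives contribute bounded multiples of $d[W^i,\mathcal N^j]$. By the Kunita–Watanabe inequality, their sum is at least $-\frac12d[\mathcal N]-C\,dt$.

The martingale part has mean zero, because $m$ and $\mathcal N$ are bounded on each $[0,T]$. Let $f(t)=E\Psi_t$, so that $|\sqrt f-\phi|\le C$. With $a=\kappa/8$ we obtain
$$df\ge\big(\tfrac\kappa2\phi^2-C(1+\|\zeta_t\|^2)\big)dt\ge\big(2af-C(1+\|\zeta_t\|^2)\big)dt .$$
Hence $f(t)\ge e^{2a(t-s)}f(s)-CJ^2$. Taking square roots proves the lemma. ∎

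**Proposition 7.** *Assume (P). Then $S\le CJ$.*

*Proof.* Fix $0<\ell\le\frac18$ and put
$$\eta=\sqrt\ell\,S+J/\sqrt\ell .$$
The constants below do not depend on $\ell$. By (3.3) and Proposition 4,
$$\int_U\|b_t\|\,dt\le C\sqrt\ell\,(J+S)\le C\eta\qquad\text{for intervals with }|U|\le2\ell.\tag{4.1}$$

By (F3), the time reversal of $\nu$ has the same $I$ and $S$, and everything proved so far applies to it. Let $\hat\phi(t)$ be its function $\phi$, evaluated at $1-t$. Lemma 6 gives
$$\hat\phi(t)\le\hat\phi(s)+CJ,\qquad 0<s\le t\le1.\tag{4.2}$$

We compare $\phi$ and $\hat\phi$ through the increment $V=\beta_{t+\ell}-\beta_t$, where $0<t<1-\ell$. By Lemma 5,
$$E[V\mid\mathcal F_t]=\ell m_t+E\Big[\int_t^{t+\ell}\big(\zeta_r+(t+\ell-r)A_rb_r\big)dr\;\Big|\;\mathcal F_t\Big].$$
With (4.1), this yields $\ell\phi(t)\le\|V\|+\sqrt{\ell I}+C\ell\eta$.

Now compute $\|V\|$ from the reversed path, which is also a Brownian motion with drift. By (F3) and (4.2),
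$$\|V\|\le\sqrt{n\ell}+\sqrt{\ell I}+\int_t^{t+\ell}\hat\phi(r)\,dr\le\ell\hat\phi(t)+C\ell\eta .$$
Thus $\phi(t)\le\hat\phi(t)+C\eta$. Exchanging the two directions of time, we conclude that
$$|\phi-\hat\phi|\le C\eta\qquad\text{on }[2\ell,1-2\ell].$$
Together with (4.2), this gives
$$\phi(t)\le\phi(2\ell)+C\eta,\qquad2\ell\le t\le1-2\ell.\tag{4.3}$$

On the other hand, Lemma 6 gives $\phi(\frac34)\ge e^{a/2}\phi(2\ell)-CJ$. Hence $(e^{a/2}-1)\phi(2\ell)\le C\eta$. By (4.3), $\phi\le C\eta$ on all of $[2\ell,1-2\ell]$. Using (4.1) on the two remaining intervals,
$$S\le\sqrt n+\int_0^1\|b_t\|\,dt\le C\eta=C\sqrt\ell\,S+CJ/\sqrt\ell .$$
Choose $\ell$ with $C\sqrt\ell\le\frac12$. Since $S<\infty$, the result follows. ∎

## 5. Proofs of Theorem 1 and Proposition 2

### The inequality (1.1)

Propositions 4 and 7 give
$$H\le C(1+I)\tag{5.1}$$
on $\Omega_{x,y}$, uniformly in $x$ and $y$. For a cylinder function $F$, take $\rho$ proportional to $F^2+\epsilon$ and let $\epsilon\to0$. This gives (1.1), which extends to $\mathcal D$ by Fatou's lemma.

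On $LM$, let $D^s$ be the gradient for loops pinned at time $s$. A partition of unity on the circle shows that $|DF|^2$ is comparable to $|D^0F|^2+|D^{1/2}F|^2$. In particular, closability on $LM$ follows from the pinned case.

Let $\nu=\rho\mu$ on $LM$, with entropy $H$ and Fisher information $I$. Let $H_s$ be the entropy of the law of $\gamma_s$ under $\nu$ relative to its law under $\mu$. Condition on $\gamma_s$ and apply (5.1). The chain rule for entropy gives
$$H\le H_s+C(1+I),\qquad s=0,\tfrac12 .$$
Under $\mu$, the pair $(\gamma_0,\gamma_{1/2})$ has a bounded density with respect to the product of its marginals. Relative entropy is superadditive for a product reference measure, so $H_0+H_{1/2}\le H+C$. Adding the two displayed inequalities proves (5.1), and hence (1.1), on $LM$.

### Functions of zero energy

The next lemma is a known ergodicity property; see [A98, E03]. We derive the form we need from a local inequality of Chen, Li and Wu [CLW11, §3], which builds on [E03]. It states that on a closed manifold there are $r,c,C>0$ such that, for bridges of sufficiently small duration $\tau$ whose endpoints are at distance less than $r$,
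$$\operatorname{Var}F\le C\mathcal E(F)+Ce^{-c/\tau}\|F\|_\infty^2\tag{5.2}$$
for all cylinder functions $F$.

**Lemma 8.** *If $F\in\mathcal D$ and $\mathcal E(F)=0$, then $F$ is almost surely constant on each component of $\Omega$.*

*Proof.* Functions of zero energy are stable under Lipschitz compositions and $L^2$ limits. So we may assume that $F$ is an indicator function.

First let $\Omega=\Omega_{x,y}$. Let $f_N(z_1,\dots,z_{N-1})$ be the conditional expectation of $F$ given $\gamma_{i/N}=z_i$. With $z_0=x$ and $z_N=y$, let
$$U_N=\{z:\ d(z_{i-1},z_i)<r\text{ for all }i\}.$$
Given $z$, the $N$ pieces of the path are independent bridges. Apply the tensorization inequality for variance and (5.2) to uniformly bounded cylinder approximations of $F$. In the limit,
$$f_N(1-f_N)\le CNe^{-cN}\qquad\text{a.e. on }U_N.$$

Moreover $f_N\in W^{1,2}(M^{N-1})$. To see this, recall the formula for the derivative of a bridge expectation with respect to its starting point [E03; CLW11, §2]. For a cylinder function $F'$, the derivative in the direction $u_0h_0$ is
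$$\mu(\partial_hF')-\operatorname{Cov}\Big(F',\int\langle\dot h+Ah,d\beta\rangle\Big),$$
where $h$ is affine and vanishes at the other endpoint. By (F1), the stochastic integral is bounded in $L^2$ uniformly in the endpoints. Apply this to the two pieces adjacent to each $z_i$. It follows that conditional expectation is bounded from $\mathcal D$ to $W^{1,2}$.

For large $N$, then, $f_N$ is a Sobolev function that omits the values $(\frac14,\frac34)$ on $U_N$. So $1_{\{f_N>1/2\}}$ is a.e. constant on each component of $U_N$. By uniform continuity of a homotopy, any two homotopic paths determine points in the same component of $U_N$ for all large $N$. Finally, $f_N\to F$ almost surely along $N=2^j$. This proves the pinned case.

Now let $\mathcal C$ be a component of $LM$. Let $\hat M$ be the covering space of $M$ consisting of the pairs $(z,\alpha)$ with $\alpha\in\pi_1(M,z)$ in the free homotopy class $\mathcal C$. A loop in $\mathcal C$, based at time $s$, determines a point $\pi_s\in\hat M$. Conditioning on $\gamma_0$ and on $\gamma_{1/2}$, the pinned case gives $F=f(\pi_0)=f'(\pi_{1/2})$ almost surely on $\mathcal C$. Every pair of points of $\hat M$ is realized by a loop, and every homotopy class of paths has positive bridge measure. Hence $(\pi_0,\pi_{1/2})$ has a positive density on $\hat M\times\hat M$, and $f$ is constant. ∎

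### End of the proof of Theorem 1

Distinct components are at uniform distance at least the injectivity radius. By (F5), the indicator of a component $\mathcal C$ lies in $\mathcal D$ and has zero energy. Applying (1.1) to it gives $\mu(\mathcal C)\ge e^{-C}$, so there are finitely many components. The form restricted to $\mathcal C$ inherits (1.1) and is irreducible by Lemma 8. By (F4) it satisfies the LSI. The Poincaré inequality follows by linearizing at the constants. ∎

### Proof of Proposition 2

Let $M\subset\mathbb R^{n+1}$ be a smooth closed convex hypersurface containing the flat cylinder $S^1\times\mathbb B$, where $\mathbb B$ is the open unit ball of $\mathbb R^{n-1}$. In the based case take $x\in S^1\times\{0\}$.

Let $U_j$ be the set of loops in $S^1\times\mathbb B$ with winding number $j$. Let $U_j'\subset U_j$ consist of those lying in $S^1\times\frac12\mathbb B$. By the product structure, $\mu(U_j')/\mu(U_j)$ is a positive number independent of $j$. The sets $U_j$ are disjoint, so $\mu(U_j)\to0$.

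Let $F_j$ be the uniform distance to the complement of $U_j$. Then $F_j\ge\frac12$ on $U'_j$, so (F5) gives $\mathcal E(F_j)\le C\mu(U_j)\le C\mu(F_j^2)$. But Jensen's inequality gives $\operatorname{Ent}(F_j^2)\ge\mu(F_j^2)\log(1/\mu(U_j))$. So (1.1) fails. ∎

## 6. Loop groups: proof of Theorem 3

In this section $\partial_h$, $D$, $\mathcal E$ and $\mathcal D$ refer to the invariant metric. Put
$$\beta_t=\int_0^t\circ\,d\gamma\,\gamma^{-1},\qquad\beta(f)=\int_0^1\langle f,d\beta\rangle,\qquad R=\beta_1,\qquad L=\int_0^1\gamma^{-1}\circ d\gamma .$$
Each half of the loop has a bounded density with respect to Wiener measure, when the second half is read backwards. So $f\mapsto\beta(f)$ is bounded from $L^2([0,1],\mathfrak g)$ to every $L^p(\mu)$ with $p<\infty$. Also, $\sup_t|\beta_t|$ and $|L|$ have all exponential moments.

The variables $\beta(f)$ and $L$ lie in $\mathcal D$, their gradients have all moments, and
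$$\partial_h\beta(f)=\int_0^1\langle f,\dot h\rangle\,dt+\beta([f,h]),\qquad\partial_hL=\int_0^1\mathrm{Ad}(\gamma_t^{-1})\dot h_t\,dt.\tag{6.1}$$
These standard formulas follow by approximating $\beta$ and $L$ by sums of $\log(\gamma_{t_{i+1}}\gamma_{t_i}^{-1})$ and $\log(\gamma_{t_i}^{-1}\gamma_{t_{i+1}})$, with $\log$ cut off equivariantly near $e$.

We use three results of Malliavin–Malliavin [MM] and Gross [G91, G93].

* For $h\in\mathbb H$ and $Z\in\mathcal D$, we have $\mu(\partial_hZ)=\mu(Z\beta(\dot h))$.
* If $k_t=\exp(tX)$ and $\exp X=e$, the law of $\gamma k$ under $\mu$ is $\exp(\langle X,L\rangle-\frac12|X|^2)\,\mu$.
* Only constants have zero energy.

Define $\rho,\nu,E,\|\cdot\|,H,I$ as in §3.

### Step 1: (1.2) holds with $\theta=\frac12$

Fact (F2) holds here with $u_t$ equal to right translation by $\gamma_t$, with $A=0$, and with $q=-\operatorname{ad}h$. So the derivation of (3.5) applies unchanged. Since $\langle e_j,[e_j,\cdot\,]\rangle=0$, we now have $\Theta=n$ and $\mathrm{Err}=-n$. By (3.5) and (3.6),
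$$H\le\frac I2+\frac{\|\beta_T\|^2}T-\frac{\|h_T\|^2}{2T}+C.$$
Both $\beta_T$ and $h_T$ tend to $R$ in $L^2(\nu)$ as $T\to1$. Therefore
$$\operatorname{Ent}_\mu(F^2)\le2\mathcal E(F)+\mu\big((\tfrac12|R|^2+C)F^2\big).\tag{6.2}$$
This extends from cylinder functions to bounded $F\in\mathcal D$ by approximation, and then to all of $\mathcal D$ by truncation.

### Step 2: a Hardy inequality

Let $Y$ be the supremum of $\|\beta(\dot h)\|$ over the unit ball of $\mathbb H$. It is finite. We claim that
$$Y^2+E|R|\le C(1+I).\tag{6.3}$$

For $f\in L^2$ with mean $\bar f$, we have
$$\beta(f)=\langle\bar f,R\rangle+\beta(f-\bar f),\qquad\|\beta(f-\bar f)\|\le Y\|f\|_{L^2}.\tag{6.4}$$
Integration by parts reads
$$E[Z\beta(\dot h)]=E[\partial_hZ+Z\,\partial_h\log\rho].\tag{6.5}$$
Take $Z=\beta(\dot h)$ with $h$ in the unit ball. By (6.1) and (6.4), $Y^2\le1+C(E|R|+Y)+Y\sqrt I$. Hence
$$Y^2\le C(1+I+E|R|).\tag{6.6}$$

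Next put $a_h=\int_0^1[\dot h,h]\,dt$. For $h_t=X_1\sin2\pi t+X_2(1-\cos2\pi t)$, one finds $a_h=-2\pi[X_1,X_2]$. Reversing time changes the sign of $a_h$. Since $\mathfrak g=[\mathfrak g,\mathfrak g]$, we can fix a finite family of such $h$ whose vectors $a_h$ span $\mathfrak g$ and occur in opposite pairs.

For $\lambda\ge1$ let
$$w=(\lambda^2+|R|^2)^{1/2},\qquad\chi_h=|a_h|-\langle a_h,R\rangle/w\in[0,2|a_h|].$$
By (6.1) and (6.4), $\partial_hR=[\int_0^1h\,dt,R]+V_h$ with $\|V_h\|\le CY$. So $|\partial_h\chi_h|\le C(1+|V_h|/\lambda)$. Taking $Z=\chi_h\beta(\dot h)$ in (6.5) gives
$$0\le E[\chi_h\beta(\dot h)^2]\le E[\chi_h\langle a_h,R\rangle]+C\big(1+Y+Y\sqrt I+Y^2/\lambda\big).$$
Now sum over the family. The terms $|a_h|\langle a_h,R\rangle$ cancel in pairs, so for some $c>0$,
$$\sum_h\chi_h\langle a_h,R\rangle=-\sum_h\frac{\langle a_h,R\rangle^2}w\le-c\,\frac{|R|^2}w\le-c\,(|R|-\lambda).$$
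Thus $E|R|\le C\lambda(1+I)+CY^2/\lambda$, with $C$ independent of $\lambda$. For large $\lambda$, this and (6.6) prove (6.3).

In particular, for cylinder functions $F$,
$$\mu\Big(\Big(|R|+\int_0^1|\beta_t-tR|^2dt\Big)F^2\Big)\le C\big(\mathcal E(F)+\mu(F^2)\big).\tag{6.7}$$

### Step 3: the spectral gap

Let $F$ be a cylinder function with $\mathcal E(F)+\mu(F^2)=1$. Let $\chi:\mathfrak g\to[0,1]$ be smooth, equal to $1$ on the unit ball, and supported in the ball of radius $2$. For $r\ge1$ put $F_r=\chi(R/r)F$.

Since $\partial_hR=-\int_0^1[\dot h,\beta]\,dt$, we have
$$|DR|^2\le C|R|^2+C\int_0^1|\beta_t-tR|^2dt.$$
So (6.7) gives $\mathcal E(F_r)\le C$. Then (6.2) gives $\mu(F_r^2\log_+F_r^2)\le Cr^2$. Using (6.7) again on $\{|R|>r\}$, we get for $Q>1$
$$\mu\big(F^21_{\{F^2>Q\}}\big)\le\frac Cr+\frac{Cr^2}{\log Q}.$$
Choose $r$ and then $Q$, independently of $F$, so that the right side is at most $\frac14$. Then
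$$\mu(F^2)\le\tfrac14+\sqrt Q\,\mu(|F|)\le\tfrac12+Q\,\mu(|F|)^2.$$
By homogeneity and closure, $\mu(F^2)\le\mathcal E(F)+2Q\,\mu(|F|)^2$ on $\mathcal D$. Now (F4) proves (a).

### Step 4: the coefficient $\frac12$ is optimal

Suppose that (1.2) holds. We may assume $\theta\ge0$. Fix $\delta>0$. Uniform neighbourhoods of the constant loop have positive measure, and cylinder functions are dense in $L^2(\mu)$. So there is a cylinder function $F_0$ with $\mu(F_0^2)=1$ and
$$\mu\Big(F_0^2\int_0^1\|\mathrm{Ad}(\gamma_t)-\mathrm{Id}\|_{\rm op}^2\,dt\Big)\le\delta .$$
For $X$ with $\exp X=e$, let $k_t=\exp(tX)$ and
$$F(\gamma)=F_0(\gamma k^{-1})\exp\big(\tfrac12\langle X,L(\gamma)\rangle-\tfrac14|X|^2\big).$$
Then $F\in\mathcal D$, and $F^2\mu$ is the law of $\gamma k$ under $F_0^2\mu$. We let $|X|\to\infty$ with $F_0$ fixed.

We have
$$\langle X,L(\gamma k)\rangle=|X|^2+\langle X,L(\gamma)\rangle,\qquad R(\gamma k)=R(\gamma)+\int_0^1\mathrm{Ad}(\gamma_t)X\,dt.$$
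Therefore
$$\operatorname{Ent}_\mu(F^2)=\tfrac12|X|^2+O(|X|),\qquad\mu(|R|^2F^2)\le|X|^2+O(|X|).$$
Since $\int_0^1\dot h\,dt=0$, formula (6.1) gives
$$|D\langle X,L\rangle|^2\le\int_0^1|\mathrm{Ad}(\gamma_t)X-X|^2dt.$$
The right side is unchanged by $\gamma\mapsto\gamma k$, and $\partial_h$ commutes with right translations. Hence
$$\mathcal E(F)\le2\mathcal E(F_0)+\tfrac12\delta|X|^2 .$$
Substitute these estimates in (1.2) and divide by $|X|^2$. In the limit, $\frac12\le\frac12C\delta+\theta$. Since $\delta$ was arbitrary, $\theta\ge\frac12$. Together with Step 1, this proves (b). ∎

## References

[A96] S. Aida, Logarithmic Sobolev inequalities on loop spaces over compact Riemannian manifolds, in *Stochastic Analysis and Applications*, World Scientific, 1996, 1–19.

[A98] S. Aida, Uniform positivity improving property, Sobolev inequalities, and spectral gaps, *J. Funct. Anal.* 158 (1998).

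[A15] S. Aida, Asymptotics of spectral gaps on loop spaces over a class of Riemannian manifolds, *J. Funct. Anal.* 269 (2015); arXiv:1401.6739.

[AE] S. Aida, K. D. Elworthy, Differential calculus on path and loop spaces I, *C. R. Acad. Sci. Paris* 321 (1995).

[B] J.-M. Bismut, *Large Deviations and the Malliavin Calculus*, Birkhäuser, 1984.

[CLW10] X. Chen, X.-M. Li, B. Wu, A Poincaré inequality on loop spaces, *J. Funct. Anal.* 259 (2010).

[CLW11] X. Chen, X.-M. Li, B. Wu, A concrete estimate for the weak Poincaré inequality on loop space, *Probab. Theory Related Fields* 151 (2011); arXiv:0910.4846.

[C] G. Conforti, A second order equation for Schrödinger bridges with applications to the hot gas experiment and entropic transportation cost, *Probab. Theory Related Fields* 174 (2019).

[D92] B. Driver, A Cameron–Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold, *J. Funct. Anal.* 110 (1992).

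[D94] B. Driver, A Cameron–Martin type quasi-invariance theorem for pinned Brownian motion on a compact Riemannian manifold, *Trans. Amer. Math. Soc.* 342 (1994).

[D04] B. Driver, Curved Wiener space analysis, arXiv:math/0403073.

[DL] B. Driver, T. Lohrenz, Logarithmic Sobolev inequalities for pinned loop groups, *J. Funct. Anal.* 140 (1996).

[DR] B. Driver, M. Röckner, Construction of diffusions on path and loop spaces of compact Riemannian manifolds, *C. R. Acad. Sci. Paris* 315 (1992).

[E02] A. Eberle, Absence of spectral gaps on a class of loop spaces, *J. Math. Pures Appl.* 81 (2002).

[E03] A. Eberle, Local spectral gaps on loop spaces, *J. Math. Pures Appl.* 82 (2003).

[Fa] S. Fang, Inégalité du type de Poincaré sur l'espace des chemins riemanniens, *C. R. Acad. Sci. Paris* 318 (1994).

[FM] S. Fang, P. Malliavin, Stochastic analysis on the path space of a Riemannian manifold I, *J. Funct. Anal.* 118 (1993).

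[Fö] H. Föllmer, Time reversal on Wiener space, *Lecture Notes in Math.* 1158, Springer, 1986.

[GM] F.-Z. Gong, Z.-M. Ma, The log-Sobolev inequality on loop space over a compact Riemannian manifold, *J. Funct. Anal.* 157 (1998).

[GRW] F.-Z. Gong, M. Röckner, L. Wu, Poincaré inequality for weighted first order Sobolev spaces on loop spaces, *J. Funct. Anal.* 185 (2001).

[G91] L. Gross, Logarithmic Sobolev inequalities on loop groups, *J. Funct. Anal.* 102 (1991).

[G93] L. Gross, Uniqueness of ground states for Schrödinger operators over loop groups, *J. Funct. Anal.* 112 (1993).

[H97] E. P. Hsu, Logarithmic Sobolev inequalities on path spaces over Riemannian manifolds, *Comm. Math. Phys.* 189 (1997).

[H02] E. P. Hsu, *Stochastic Analysis on Manifolds*, Amer. Math. Soc., 2002.

[L] J. Lehec, Representation formula for the entropy and functional inequalities, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).

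[MRT] Y. Maeda, S. Rosenberg, F. Torres-Ardila, The geometry of loop spaces I: $H^s$-Riemannian metrics, *Internat. J. Math.* 26 (2015).

[MM] M.-P. Malliavin, P. Malliavin, Integration on loop groups I: quasi invariant measures, *J. Funct. Anal.* 93 (1990).

[Mi] L. Miclo, On hyperboundedness and spectrum of Markov operators, *Invent. Math.* 200 (2015).

[W] F.-Y. Wang, Criteria of spectral gap for Markov operators, *J. Funct. Anal.* 266 (2014); arXiv:1305.4460.
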